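\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Qp}{{\Q_p}}
\newcommand{\Zp}{{\Z_p}}
\newcommand{\grn}{\mathfrak n}
\newcommand{\grd}{\mathfrak d}
\newcommand{\grp}{\mathfrak p}
\newcommand{\eps}{\epsilon}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\bV}{\mathbf V}
\newcommand{\sU}{\mathsf U}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
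\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\one}{\mathbf 1_{\mathrm{int}}}
\numberwithin{equation}{subsection}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{rmk}[subsubsection]{Remark}

\title[A converse theorem without ordinarity]{A converse to the Gross--Zagier--Kolyvagin theorem for Hilbert modular forms, without ordinarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over a real quadratic field, without complex multiplication and of non-square conductor, and let $p$ be a split prime of good reduction. We prove that
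$$
\mathrm{corank}_\Zp\Sel_{p^\infty}(E)=r\leq 1\implies \ord_{s=1}L(E,s)=r.
$$
The prime $p$ may be supersingular or equal to $2$, and nothing is assumed about $E[p]$. We prove the same for the abelian varieties attached to Hilbert newforms of parallel weight two over any real abelian field, including $\Q$, and over any totally real field that satisfies Leopoldt's conjecture at $p$. The proof shows that a torsion Heegner point forces a $p$-adic theta series on $U(2,2)$ to be cuspidal. Deforming this series then produces a Selmer class that global duality forbids.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d$, and let $f$ be a Hilbert newform over $F$ of parallel weight two, level $\grn$, and trivial character. We assume throughout that
\begin{gather}
\text{$d$ is odd or $\grn$ is not a square,}\tag{JL}\\
\text{$f$ does not have complex multiplication.}\tag{ncm}
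\end{gather}
Let $M_f$ be the Hecke field of $f$. By (JL), the Jacobian of a Shimura curve over $F$ has a quotient $A_f$ of dimension $[M_f:\Q]$ whose $L$-function is the product of those of the conjugates of $f$. The theorem of Gross, Zagier, and Kolyvagin \cite{GZ,Ko}, as extended to this setting in \cite{ZhS,YZZ,Ne2}, asserts that for $r=0$ or $1$
\begin{equation}
\ord_{s=1}L(f,s)=r\implies \rank_\Z A_f(F)=[M_f:\Q]\,r\ \text{ and }\ \#\Sha(A_f)<\infty.\tag{GZK}
\end{equation}
Let $\lambda\mid p$ be a prime of $M_f$, and let $V=V_\lambda A_f$ be the two-dimensional $\lambda$-adic representation of $G_F$. The conclusion of (GZK) implies that the Bloch--Kato Selmer group $H^1_f(F,V)$ has dimension $r$. The converse problem is to recover the order of vanishing from this dimension.

For $F=\Q$ and $r=1$, the first converses for forms without complex multiplication are due to Skinner \cite{Sk} and W.~Zhang \cite{ZhW}. Skinner's main theorem assumes a squarefree level, a good ordinary prime $p\geq5$, an irreducible and suitably ramified residual representation, and the injectivity of restriction to $p$ on the Selmer group. Later work has relaxed these conditions in many ways \cite{CGLS,CW,Sw,BSTW}. For every elliptic curve over $\Q$, Kim \cite{Ki} showed that rank one and finite $\Sha$ imply analytic rank one, and OpenAI \cite{OA} has announced the Selmer converse at every prime; see \cite{BT} for an account. Less is known when $F\neq\Q$. Wan \cite{Wa} treats $r=0$ at good ordinary primes, under residual hypotheses. Bansal, Jha, Pal, and Venkat \cite{BJPV} treat $r=1$ for certain elliptic curves over real quadratic fields, at an inert prime of split multiplicative reduction.

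In this paper we prove a converse over totally real fields with no hypothesis on the slopes of $f$, on its residual representation, or on restriction to $p$. Recall Leopoldt's conjecture for $F$ and $p$:
\begin{equation}
\text{the $p$-adic logarithm $\CO_F^\times\otimes\Qp\to F\otimes\Qp$ is injective.}\tag{Leo}
\end{equation}
It holds for all $p$ when $F/\Q$ is abelian, by a theorem of Brumer \cite{Br}.

\begin{mainthm}{A}\label{thmA}
Let $p$ be a prime that splits completely in $F$ and is prime to $\grn$. Suppose that $F/\Q$ is abelian or, more generally, that {\rm(Leo)} holds. Then for every $\lambda\mid p$ and for $r=0$ or $1$,
$$
\dim H^1_f(F,V)=r\implies\ord_{s=1}L(f,s)=r.
$$
In that case $\rank_\Z A_f(F)=[M_f:\Q]\,r$ and $\Sha(A_f)$ is finite.
\end{mainthm}

Elliptic curves over real quadratic fields are modular \cite{FLS}, so we obtain:

\begin{mainthm}{A$'$}
Let $E$ be an elliptic curve over a real quadratic field $F$, without complex multiplication and of non-square conductor. Let $p$ be a prime that splits in $F$ and above which $E$ has good reduction. If $\Sel_{p^\infty}(E/F)$ has corank $r\leq1$, then $\ord_{s=1}L(E,s)=\rank_\Z E(F)=r$ and $\Sha(E)$ is finite.
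\end{mainthm}

Since no ordinary prime is needed, Theorem \ref{thmA} also gives the exact converse of (GZK).

\begin{mainthm}{A$''$}
If $F/\Q$ is abelian, then for $r=0$ or $1$,
$$
\rank_\Z A_f(F)=[M_f:\Q]\,r\ \text{ and }\ \#\Sha(A_f)<\infty\implies\ord_{s=1}L(f,s)=r.
$$
\end{mainthm}

For $F=\Q$ this is \cite[Thm.~A]{Sk} for all non-CM newforms of any level $N$. Likewise, applying Theorem \ref{thmA} to $f$ and to its twist by a quadratic field $K$ of discriminant $D$ gives the conclusion of \cite[Thm.~B]{Sk} under the sole hypotheses $p\nmid ND$ and $\dim H^1_f(K,V)=1$. For elliptic curves over $\Q$ our results are contained in those announced in \cite{OA}, which we do not use. We know of no earlier rank one converse for general non-CM forms at non-ordinary primes when $F\neq\Q$. Nor do we know of one covering all good primes $\lambda$ when $\dim A_f>1$.

One would like Theorem \ref{thmA} for all $F$ and all $p$. We do not prove this; Remark \ref{hyps} says where each hypothesis is used.

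We deduce Theorem \ref{thmA} from a result over a CM field. If $d$ is even, fix a prime $v_0$ dividing $\grn$ to an odd power. If $d$ is odd, every mention of $v_0$ is to be ignored. Let $\grd$ be the different of $F$. For a quadratic extension $K/F$ with character $\eta$, put $L(f,K,s)=L(f,s)L(f\otimes\eta,s)$.

\begin{mainthm}{B}\label{thmB}
Let $p$ split completely in $F$ and be prime to $\grn$. Let $K/F$ be a totally imaginary quadratic extension in which $v_0$ is inert and all other primes dividing $2p\grn\grd$ split. Then $\dim H^1_f(K,V)$ is odd. If it equals $1$ and {\rm(Leo)} holds, then $\ord_{s=1}L(f,K,s)=1$.
\end{mainthm}

The root number of $L(f,K,s)$ is $(-1)^d\eta(\grn)=-1$, so the task is to show that a Heegner point is non-torsion. Suppose that it is torsion. We move $f$ in a $p$-adic family and twist by an anticyclotomic character $\chi$. For a well-chosen inert prime $q$, a member of the family close to $f$ satisfies the level-raising condition at $q$ exactly, and not only modulo a power of $p$. Reducing CM points modulo $q$ then produces a $p$-adic eigenform on a definite quaternion algebra whose toric period has a zero close to $\chi=1$. Global duality shows that the corresponding Selmer group is zero.

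We reach a contradiction by showing that a vanishing period produces a Selmer class. For this we lift the quaternionic form to a theta series on $U(2,2)$. Its degenerate Fourier coefficients are toric periods, and its non-degenerate ones are values of the quaternionic form itself. So it is cuspidal, and it is non-zero for an elementary reason. No non-vanishing modulo $p$ is required, which is why there are no residual hypotheses. The series defines a point of the cuspidal eigenvariety with Galois representation $(V'\otimes\chi)\oplus1\oplus\eps$, where $V'$ is close to $V$ and $\eps$ is the cyclotomic character. Ribet's method then yields either the Selmer class or a counterexample to (Leo).

Several of these ideas have a history. The relation between Heegner points modulo $q$ and definite periods is due to Bertolini and Darmon \cite{BD}. Its use for converse theorems is due to W.~Zhang \cite{ZhW}, and was extended by Sweeting \cite{Sw}. Level raising on eigencurves was studied by Newton \cite{New}, and Heegner classes in Coleman families in \cite{JLZ}. The construction of Selmer classes by deforming non-tempered forms is that of Bella\"iche and Chenevier \cite{BC} and, on $U(2,2)$, of Skinner and Urban \cite{SU}. A theta lift whose boundary values are controlled by toric periods is also central to \cite{OA}. There it lives on $U(3,1)$ and is linked to Heegner points through their $p$-adic logarithms.

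\section{The proof of Theorem \ref{thmB}}

Fix an isomorphism $\overline\Q_p\cong\C$. Coefficients lie in a finite extension $L$ of $M_{f,\lambda}$, which we enlarge freely. We write $\Frob_v$ for an arithmetic Frobenius and $c$ for a complex conjugation. Class field theory sends uniformizers to geometric Frobenius elements, so $\eps(x)=x|x|$ on $\Q_p^\times$.

Let $S_0$ be the set of primes dividing $2\grn\grd$ but not $pv_0$. Let $S$ consist of $S_0$, $v_0$, the primes above $p$, and the primes ramified in $K$. For $v\in S_0$ and for $v\mid p$ we fix a factorization $v=w\bar w$ in $K$. Put $F_p=F\otimes\Qp=\Q_p^d$, and let $\pi$ be the automorphic representation of $f$.

\subsection{Galois representations and $(\varphi,\Gamma)$-modules}\label{phiGamma}
Write $D(\cdot)$ for the $(\varphi,\Gamma)$-module over the Robba ring of a representation of $G_\Qp$. Write $\CR(\delta)$ for the rank one module of a character $\delta$ of $\Q_p^\times$. The space $\Hom(\CR(\delta),\CR(\delta'))$ is a line if $\delta/\delta'=x^k$ for an integer $k\geq0$, and is zero otherwise. In particular,
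\begin{equation}\label{hom0}
\Hom(\CR(\delta),\CR(\delta'))=0\quad\text{if }\delta(p)/\delta'(p)\notin p^\Z.
\end{equation}
The cohomology of an affinoid family of Galois representations or of $(\varphi,\Gamma)$-modules is computed by a perfect complex that commutes with base change \cite{KPX,Po}. The dimensions of the cohomology groups of the fibers are therefore upper semicontinuous.

Suppose a reduced rigid space carries a pseudo-representation, with semisimple specializations $\rho_y$. Locally, after a proper surjective base change, it comes from a family of representations whose general fiber is semisimple \cite[Lem.~7.8.11]{BC}. By semicontinuity and noetherian induction, each of the following conditions on $y$ is then Zariski closed:
\begin{itemize}
\item at a given place, $\rho_y$ is unramified, or has a given analytically varying character as a subrepresentation, or as a quotient;
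\item at a place above $p$, $\wedge^iD(\rho_y)$ receives a non-zero map from a given analytically varying $\CR(\delta_y)$.
\end{itemize}
For representations of $G_K$, the condition that $\rho_y$ contain $\psi\oplus\eps\psi^{-c}$ for some character $\psi$ is also closed, because flag varieties are proper.

If $V'$ is two-dimensional with determinant $\eps$, a \emph{triangulation with parameter $\delta$} is an exact sequence
$$
0\to\CR(\eps\delta)\to D(V')\to\CR(\delta^{-1})\to0.
$$

\begin{lem}\label{triang}
Let $\CV$ be a family of such representations over a reduced affinoid. Let $\delta$ be a family of characters with $\Hom(\CR(\eps\delta_y),D(\CV_y))\neq0$ for all $y$. If $\CV_z$ has a triangulation with parameter $\delta_z$ and $\delta_z(p)^2\notin p^\Z$, then this extends to a triangulation of $\CV$ with parameter $\delta$ near $z$.
\end{lem}

\begin{proof}
By \eqref{hom0} the space of homomorphisms is a line at $z$, hence at all nearby points. So the first differential of the perfect complex computing it has constant rank. As the base is reduced, its kernel is invertible and commutes with base change. A generator is saturated at $z$, hence near $z$.
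\end{proof}

For $v\mid p$ choose a root $\alpha_v$ of $X^2-a_v(f)X+p$ of valuation at most $1/2$. By weak admissibility, the Hodge line in $D_{cris}(V|_{G_{F_v}})$ is not a $\varphi$-eigenline for $\alpha_v/p$. So $V|_{G_{F_v}}$ has a triangulation whose parameter is the unramified character $p\mapsto\alpha_v$. Moreover $\alpha_v^2\neq p$. Otherwise $\varphi$, which is semisimple because it comes from an abelian variety over $\mathbb F_p$, would be the scalar $\alpha_v/p$ (this is the argument of \cite{CE}). Since $\alpha_v$ has complex absolute value $\sqrt p$, we get $\alpha_v^2\notin p^\Z$.

\subsection{Distributions and a family through $f$}\label{family}
Fix a prime $\grp\mid p$ of $F$. Let $\Gamma_\grp\cong\Zp$ be the Galois group of the ring class tower of $K$ of conductor $\grp^\infty$, modulo torsion. We view its characters $\chi$ as characters of $\A_{K,f}^\times/K^\times\A_{F,f}^\times$. They are unramified away from $p$, and $\chi_{\bar w}=\chi_w^{-1}$ at split primes.

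The level $\grn$, the discriminant of $K/F$, and $\grp$ are pairwise coprime, and the root number is $-1$. So by the theorem of Cornut and Vatsal \cite[Thm.~1.5]{CV2} there is a character $\chi_1$ of $\Gamma_\grp$ of finite order with
\begin{equation}\label{CV}
\chi_1^2\neq1\quad\text{and}\quad L'(f,\chi_1,1)\neq0.
\end{equation}
Fix a closed disc $\CX$ of characters of $\Gamma_\grp$ containing $1$ and $\chi_1$.

Let $\CW$ be a small closed disc about $0$. For $j\in\CW$ put $\delta_j(a)=\exp(j\log_pa)$ on each factor $\Z_p^\times$ of $\CO_{F_p}^\times$. Call $j$ \emph{classical} if it is a positive multiple of $2(p-1)$; it then corresponds to parallel weight $2j+2$. Given an extension $\delta=(\delta_v)$ of $\delta_j$ to $F_p^\times$, let $I(\delta)$ be the space of locally analytic functions $\xi$ of row vectors $u\in\prod_{v\mid p}(\Q_p^2\smallsetminus0)$ with $\xi(au)=\delta(a)^2\xi(u)$. The group $\mathrm{PGL}_2(F_p)$ acts by
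$$
(b\xi)(u)=\delta(\det b)^{-1}\xi(ub).
$$
Let $\Omega=\prod_{v\mid p}(\Z_p^\times\times p\Zp)$, and let $\Iw\subset\GL_2(\CO_{F_p})$ be its stabilizer, an Iwahori subgroup. Let $\CA_j\subset I(\delta)$ consist of the functions supported on $F_p^\times\Omega$ that are analytic on discs of a fixed radius, taken small in terms of $\CX$. This $\Iw$-module depends only on $j$. Let $\CD_j$ be its dual.

Cohomology with coefficients in $\CD_j$ carries the usual operators $U_v$ for $v\mid p$. The condition $U_v=\delta_v(p)$ says exactly that a distribution is additive when a ball in $\mathbb P^1(F_v)$ is cut into $p$ smaller balls. Under it, functionals on $\CA_j$ extend to $I(\delta)$.

For $\chi\in\CX$, let $\xi_\chi\in\CA_j$ be the function given on $\prod_v(\Z_p^\times\times p\Z_p^\times)$ by
$$
\xi_\chi(u)=\prod_{v\mid p}(\delta_j\chi_{\bar w})(u_{v,1})\,(\delta_j\chi_w)(u_{v,2}/p),
$$
and by zero on the rest of $\Omega$. With $K_v=K_w\times K_{\bar w}$ embedded diagonally, $t\xi_\chi=\chi(t)^{-1}\xi_\chi$ for $t\in\CO_{K,p}^\times$.

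Let $B'\supset K$ be the quaternion algebra over $F$ ramified at $v_0$ and at all real places but one. Let $R\subset B'$ be an order of reduced discriminant $\grn$ containing $\CO_K$, Eichler away from $v_0$. For $v\in S_0$ and $v\mid p$ identify $B'_v$ with $M_2(F_v)$ so that $K_v$ is diagonal and $R_v\subset M_2(\CO_v)$. For $v\nmid p$, the $R_v^\times$-invariants in the transfer of $\pi_v$ form a line. On this line the toric functional for an unramified character of $K_v^\times/F_v^\times$ is non-zero \cite{GP}.

Let $\Sh$ be the Shimura curve over $F$ of $B'^\times/F^\times$, of level $\widehat R^{p\times}\Iw$. We regard it as a stack, and do not add cusps if $F=\Q$. The modules $\CD_j$ define \'etale local systems on $\Sh$. For the construction of their cohomology in families, its slope decompositions, and the classicality of classes of small slope, see \cite{AIS,Ha}.

The $\alpha_v$ have valuation less than $1$. So the generalized eigenspace of $H^*(\Sh_{\overline F},\CD_0)$ for $(f,(\alpha_v))$ is classical. It lies in degree one and equals $V^\vee$, since the $\alpha_v$ are simple roots. After shrinking $\CW$, it therefore deforms to a free summand of rank two, with fibers
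$$
V_j^\vee\subset H^1(\Sh_{\overline F},\CD_j),\qquad V_0=V.
$$
As $V$ is absolutely irreducible, the Hecke operators act on this summand by scalars. By the density of classical weights, $V_j$ is unramified outside $S$, has determinant $\eps$, and satisfies $\tr\,\Frob_v=T_v$. By Lemma \ref{triang} the family has a triangulation at each $v\mid p$, whose parameter $\delta_v$ extends $\delta_j$ and has $\delta_v(p)=U_v$.

\subsection{Selmer groups}\label{Selmer}
Let $V'$ be a two-dimensional representation of $G_F$ with determinant $\eps$, triangulated at each $v\mid p$ with parameter $\delta_v$. For $\chi\in\CX$ put $\bV=V'\otimes\Ind_K^F\chi$. We call $(V',\chi)$ \emph{good} if
\begin{itemize}
\item[(g1)] $V'|_{G_K}$ is absolutely irreducible;
\item[(g2)] for $v\in S$ with $v\nmid p$, we have $H^*(F_v,\bV)=0$ and $H^0(F_v,\ad^0V'(1))=0$, and $V'$ has the same conductor as $V$ at $v$;
\item[(g3)] for $v\mid p$, none of $\delta_v(p)^2$, $(\delta_v\chi_w)(p)$, $(\delta_v\chi_{\bar w})(p)$ lies in $p^\Z$.
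\end{itemize}
In a family, all points close enough to a good point are good. By (ncm), purity, and \S\ref{phiGamma}, the pair $(V,\chi)$ is good whenever $\chi$ has finite order.

The representation $\bV$ has an alternating pairing into $L(1)$. For $v\mid p$ the submodule $\mathbf D_v^+=\CR(\eps\delta_v\chi_w)\oplus\CR(\eps\delta_v\chi_{\bar w})$ of $\mathbf D_v=D(\bV|_{G_{F_v}})$ is Lagrangian. For a good pair with $V'$ unramified outside $S$, put
$$
\Sel(V',\chi)=\ker\Big\{H^1(G_{F,S},\bV)\to\prod_{v\mid p}H^1(\mathbf D_v/\mathbf D_v^+)\Big\}.
$$
We identify $H^1(F,\bV)$ with $H^1(K,V'\otimes\chi)$. If $\chi$ has finite order, then $\Sel(V,\chi)=H^1_f(K,V\otimes\chi)$ \cite[\S3]{Po}. The next lemma is the usual argument for parity in families; compare \cite{Ne1,PX}.

\begin{lem}\label{alternating}
Near a good point of $\CW\times\CX$ there is an alternating matrix of analytic functions whose kernel at each $(j,\chi)$ is $\Sel(V_j,\chi)$.
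\end{lem}

\begin{proof}
Let $C$ be the Selmer complex with the conditions $\mathbf D_v^+$ at $p$ and no conditions at the rest of $S$. By (g3), the $H^1$ of its fiber is $\Sel(V_j,\chi)$. By (g2) it carries a perfect duality $C\otimes C\to\CO[-3]$, skew-symmetric up to homotopy \cite[Thm.~1.16]{Po}, \cite{Be}. By (g1) and duality, $C$ is locally a complex $\partial:C^1\to C^2$ of free modules with $\partial=0$ at the given point. Since $2$ is invertible we may take the duality to be strictly skew-symmetric. It identifies $C^2$ with the dual of $C^1$, and
$\langle\partial x,x'\rangle=\langle x,\partial x'\rangle=-\langle\partial x',x\rangle$.
\end{proof}

Let $\Sel(\ad^0V_j)\subset H^1(G_{F,S},\ad^0V_j)$ consist of the first-order deformations to which the triangulations lift, with parameters that are undeformed on $\Z_p^\times$.

\begin{lem}\label{adjoint}
$\Sel(\ad^0V_j)=0$ for $j$ near $0$.
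\end{lem}

\begin{proof}
For $j=0$ such a deformation is de Rham \cite[Prop.~2.3.4]{BC}. By purity it then lies in $H^1_f(F,\ad^0V)$. Newton and Thorne \cite{NT} prove that this group is zero for every non-CM Hilbert newform of regular weight.

In general, form the Selmer complex whose local conditions at $p$ are the endomorphisms preserving the triangulation. The derivatives of the parameters on $\Z_p^\times$ map it to $\CO(\CW)^d[-1]$. The mapping fiber is a perfect complex whose $H^1$ at $j$ is $\Sel(\ad^0V_j)$. Now use semicontinuity.
\end{proof}

\subsection{The Heegner classes}\label{Heegner}
Let $Z\to\Sh_K$ be the family of CM points indexed by the finite group $\A_{K,f}^\times/K^\times\A_{F,f}^\times\widehat\CO_K^\times$. A section $\phi\in H^0(Z_{\overline K},\CD_j)$ is an $\CO_{K,p}^\times$-equivariant function $\A_{K,f}^\times\to\CD_j$. Its \emph{period} is
\begin{equation}\label{period}
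P(\phi,\chi)=\sum_t\chi(t)\langle\phi(t),\xi_\chi\rangle,
\end{equation}
summed over this finite group. It is an analytic function of $\chi\in\CX$.

We have $H^0(\Sh_{\overline F},\CD_j)=0$. Indeed, the monodromy group contains an open group of translations, and a distribution invariant under these kills all derivatives, which are dense in $\CA_j$. So relative cohomology gives an exact sequence
\begin{equation}\label{relative}
0\to H^0(Z_{\overline K},\CD_j)\to H^1(\Sh_{\overline K},Z_{\overline K};\CD_j)\to H^1(\Sh_{\overline K},\CD_j)\to0.
\end{equation}
Pull it back to $V_j^\vee$ and push it out by $P(\cdot,\chi)$. By Shimura's reciprocity law this gives a class
$$
\kappa(j,\chi)\in H^1(G_{K,S},V_j\otimes\chi^{\pm1}).
$$
The sign depends only on conventions and plays no role. The construction works over $\CW\times\CX$, so the $\kappa(j,\chi)$ are the specializations of one continuous cocycle. If $\sigma\in G_K$ fixes $e\in V_j^\vee$ and $\chi(\sigma)=1$, then for any lift $\tilde e$ of $e$ in \eqref{relative},
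\begin{equation}\label{value}
\langle\kappa(j,\chi)(\sigma),e\rangle=P((\sigma-1)\tilde e,\chi).
\end{equation}
The left side depends only on the class of the cocycle.

\begin{prop}\label{GZprop}
We have $\kappa(0,\chi_1)\neq0$ and $\dim\Sel(V,\chi_1)=1$. If $L'(f,K,1)=0$, then $\kappa(0,1)=0$.
\end{prop}

\begin{proof}
Let $j=0$ and let $\chi$ have finite order. The smooth vectors of $I(\delta)$ form $\pi_p$, and $\xi_\chi$ is one of them. So $\kappa(0,\chi)$ is the Kummer class of the Heegner point attached to $\chi$ and to the vector that is new away from $p$ and equals $\xi_\chi$ at $p$.

This is a test vector. At $v\mid p$, the smooth functions vanishing at the two $K_v^\times$-fixed points of $\mathbb P^1$ form a copy of $C_c^\infty(K_v^\times/F_v^\times)$. The quotient is a sum of two non-unitary characters. So the toric functional is non-zero on this subspace. There it is an integral, which is non-zero on $\xi_\chi$.

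By the Gross--Zagier formula \cite[Thm.~1.2]{YZZ}, the Heegner point of a test vector is non-zero if and only if $L'(f,\chi,1)\neq0$. When it is non-zero, $H^1_f(K,V\otimes\chi)$ is a line by (ncm) and \cite[Thm.~3.2]{Ne2}. Now use \eqref{CV}.
\end{proof}

\begin{coro}\label{odd}
$\dim H^1_f(K,V)$ is odd.
\end{coro}

\begin{proof}
By Lemma \ref{alternating}, the dimensions of $\Sel(V,1)$ and $\Sel(V,\chi_1)$ both have the parity of the generic dimension on $\CX$.
\end{proof}

From now on we suppose, in order to reach a contradiction, that
\begin{equation}
\dim H^1_f(K,V)=1\quad\text{and}\quad L'(f,K,1)=0.\tag{tors}
\end{equation}
By Lemma \ref{alternating}, near $(0,1)$ the groups $\Sel(V_j,\chi)$ are then lines, spanned by the specializations $s(j,\chi)$ of one continuous cocycle.

\subsection{Raising the level}\label{raising}
Let $q\notin S$ be inert in $K$. Let $B\supset K$ be the totally definite quaternion algebra whose finite ramification is at $q$ and $v_0$. We identify $B$ and $B'$ at the finite places other than $q$, compatibly with $K$, and now let $R_q$ be the maximal order of $B_q$.

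A \emph{form of weight $j$ on $B$} is a function
$$
\phi:B^\times\backslash B^\times(\A_{F,f})/\A_{F,f}^\times\widehat R^{p\times}\to\CD_j
$$
with $\langle\phi(bk),\xi\rangle=\langle\phi(b),k\xi\rangle$ for $k\in\Iw$. Its period is defined by \eqref{period}. If $U_v\phi=\delta_v(p)\phi$ for all $v\mid p$, there are continuous functionals $\tilde\phi(b^p)$ on $I(\delta)$ with $\langle\phi(b),\xi\rangle=\langle\tilde\phi(b^p),b_p\xi\rangle$.

\begin{prop}\label{raise}
There are such a prime $q$, a sign $\nu$, a point $(j_0,\chi_0)\in\CW\times\CX$, and an eigenform $\phi_0$ of weight $j_0$ on $B$, with the same eigenvalues of $T_v$ and $U_v$ as $V_{j_0}^\vee$, such that:
\begin{itemize}
\item[(a)] $(V_{j_0},\chi_0)$ is good, $\Sel(\ad^0V_{j_0})=0$, and $\Sel(V_{j_0},\chi_0)$ is a line with non-zero restriction at $q$;
\item[(b)] the function $\tr(\Frob_q\mid V_j)-\nu(1+\Nm q)$ has a simple zero at $j_0$;
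\item[(c)] $P(\phi_0,\cdot)$ vanishes at $\chi_0$ but not identically.
\end{itemize}
\end{prop}

\begin{proof}
The class $s=s(0,1)$ comes from $H^1(F,V\otimes\eta^i)$ for $i=0$ or $1$. Put $\nu=(-1)^i$, and let $e\in V^\vee$ be a non-zero vector with $ce=\nu e$. Let $\Delta\subset G_{K,S}$ be the common kernel of $V$ and $\chi_1$. We first find $\gamma\in\Delta c$ such that
\begin{equation}\label{three}
\langle s(\gamma^2),e\rangle\neq0,\qquad
\langle\kappa(0,\chi_1)(\gamma^2),e\rangle\neq0,\qquad
\tfrac{d}{dj}\tr(\gamma\mid V_j)\big|_{j=0}\neq0.
\end{equation}
Each quantity has the form $\ell(\beta(\gamma))$. Here $\beta$ is a cocycle of $G_{F,S}$ with values in $V\otimes\eta^i$, $V\otimes\Ind\chi_1$, or $\ad^0V$, respectively, and $\ell$ is a non-zero linear form independent of $\gamma\in\Delta c$. For the first two this follows from $\beta(\gamma^2)=(1+c)\beta(\gamma)$. For the third, $\beta$ is the derivative of the family and $\ell(X)=\tr(Xc)$.

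The three classes $\beta$ are non-zero, the last because the Sen weights of $V_j$ vary. By (ncm) the three modules are irreducible and have no invariants under any open subgroup. The Lie algebra of $G_{F,S}/\Delta$ is reductive, so this group has trivial $H^1$ with values in each of them. Hence $\beta(\Delta)$ spans the module. Thus $g\mapsto\ell(\beta(gc))$ is a non-zero homomorphism $\Delta\to L$ plus a constant. Choose $g$ on which all three homomorphisms are non-zero. Then $\gamma=g^mc$ satisfies \eqref{three} for all but three integers $m$.

By Chebotarev's theorem there are inert primes $q_n$ with Frobenius elements $\gamma_n\to\gamma$. In particular $\Nm q_n\to-1$. So the functions $\tr(\gamma_n\mid V_j)-\nu(1+\Nm q_n)$ converge uniformly to $\tr(\gamma\mid V_j)$, which has a simple zero at $0$. For large $n$ they therefore have simple zeros $j_n\to0$. The eigenvalues of $\gamma_n$ on $V_{j_n}$ are $\nu$ and $\nu\Nm q_n$, and the second tends to $-\nu$. Hence there are $e_n\in V_{j_n}^\vee$ with $\gamma_ne_n=\nu e_n$ and $e_n\to e$.

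Every $\chi\in\CX$ is trivial on $\gamma^2$ and on $\gamma_n^2$. The functions
$$
P_n(\chi)=\langle\kappa(j_n,\chi)(\gamma_n^2),e_n\rangle
$$
converge uniformly on $\CX$ to $\langle\kappa(0,\chi)(\gamma^2),e\rangle$. The limit is non-zero at $\chi_1$ by \eqref{three}. It is zero at $1$ by (tors) and Proposition \ref{GZprop}. By Weierstrass preparation, for large $n$ the function $P_n$ is non-zero and has a zero $\chi_{(n)}$, with $\chi_{(n)}\to1$. Also $\langle s(j_n,\chi_{(n)})(\gamma_n^2),e_n\rangle\neq0$ for large $n$, so this class has non-zero restriction at $q_n$. Take $(q,j_0,\chi_0)=(q_n,j_n,\chi_{(n)})$ for one large $n$. Then (a) and (b) hold, using Lemma \ref{adjoint}.

The curve $\Sh$ and its tower at $p$ have good reduction at $q$. The supersingular points of the tower form the corresponding double coset spaces of $B$, Hecke-equivariantly. The element $\gamma_n^2$ acts on them through the center, hence trivially. For suitable identifications the CM point indexed by $t$ reduces to the class of $t$. For these facts see \cite[\S11]{Ca} and \cite[\S3]{CV1}.

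Form the sequence \eqref{relative} on the special fiber, with the supersingular locus in place of $Z$. Its first term is the space of forms of weight $j_0$ on $B$. Put $\phi_0=(\gamma_n^2-1)\tilde e_n$. This does not depend on the lift $\tilde e_n$, so it is an eigenform with the eigenvalues of $e_n$. Pulling back to $Z$ and using \eqref{value} gives $P(\phi_0,\chi)=P_n(\chi)$. This proves (c).
\end{proof}

\subsection{The eigencurve of $B$}\label{curve}
The representation $V_{j_0}$ is unramified at $q$. We need a nearby point at which the representation is ramified.

Consider the eigencurve over $\CW$ of forms on $B$, for the operators $T_v$ with $v\notin S\cup\{q\}$ and $U_v$ with $v\mid p$. Classical points are Zariski dense in each of its irreducible components \cite{Ch}. Let $z$ be the point defined by $\phi_0$, and let $\T$ be its completed local ring.

On a component through $z$, the conductor of a general classical point is exactly $\grn q$. Indeed it is divisible by $q$ and divides $\grn q$, while conductors can only drop under specialization and (g2) holds at $z$. So the generalized eigenspace at a general classical point is a line. It follows that $\T$ is reduced, and that the module $M$ of families of forms, localized at $z$, has generic rank one over $\T$.

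Near $z$ there is a family $\CV$ of representations with $\CV_z=V_{j_0}$. It is triangulated at $p$, by \S\ref{phiGamma} and Lemma \ref{triang}. At $q$, classical points are unramified quadratic twists of the special representation. So inertia acts unipotently on $\CV$, and a Frobenius has the constant eigenvalues $\nu$ and $\nu\Nm q$. In an eigenbasis the monodromy operator has a single entry $N\in\T$, and $N(z)=0$. The $\nu\Nm q$-eigenline $\CV^+$ is stable under $G_{F_q}$.

\begin{lem}\label{smooth}
$\T$ is a discrete valuation ring with uniformizer $N$.
\end{lem}

\begin{proof}
It suffices to show that a tangent vector killing $N$ is zero. Such a vector gives a first-order deformation of $V_{j_0}$ that is unramified at $q$ and triangulated at $p$. Let $a$ be the derivative of $j$ along it. Since $\Sel(\ad^0V_{j_0})=0$, the deformation is $a$ times the derivative of the family $V_j$. The trace of $\Frob_q$ is constant on $\CV$, so $a=0$ by Proposition \ref{raise}(b). Thus the deformation is trivial, and the $T_v$ have derivative zero. By (g3) and \eqref{hom0} the triangulation lifts uniquely to the trivial deformation, so the $U_v$ have derivative zero too. These elements and $j$ generate $\T$.
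\end{proof}

Hence $M$ is free of rank one over $\T$, and the eigenspace at $z$ and at every nearby point is a line. Let $\CC$ be the normalization of the component through $z$. The families of eigenforms over $\CC$ form an invertible sheaf. A local generator $\phi_y$ vanishes nowhere, so we may assume $\phi_z=\phi_0$.

For $(y,\chi)$ near $(z,\chi_0)$ put $\bV=\CV_y\otimes\Ind\chi$ and $\bV^+=\CV_y^+\otimes\Ind\chi$. Let $\Sel^q(y,\chi)\subset H^1(G_{F,S\cup\{q\}},\bV)$ be defined by the previous conditions at $p$, and by requiring the restriction at $q$ to come from $H^1(F_q,\bV^+)$.

\begin{lem}\label{Selzero}
$\Sel^q(y,\chi)=0$ for $(y,\chi)$ near $(z,\chi_0)$.
\end{lem}

\begin{proof}
As representations of $G_{F_q}$, we have $\bV^+=\eps\oplus\eps\eta$ and $\bV/\bV^+=1\oplus\eta$. So the $H^1$ of the corresponding Selmer complex has dimension $1+\dim\Sel^q(y,\chi)$. By semicontinuity it is enough to treat $(z,\chi_0)$.

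There $H^1(F_q,\bV)$ is the sum of the line of unramified classes and the line $H^1(F_q,\bV^+)$, and these lines are dual to each other. Let $s'\in\Sel^q(z,\chi_0)$. Its local pairings with $s(j_0,\chi_0)$ vanish away from $q$, so by global reciprocity the pairing at $q$ vanishes too. By Proposition \ref{raise}(a), $s'$ therefore restricts to zero at $q$. Then $s'\in\Sel(V_{j_0},\chi_0)$, and (a) gives $s'=0$.
\end{proof}

For $b\in B^\times(\A_{F,f}^p)$ let $P_b(\phi,\chi)$ be the period of the right translate of $\phi$ by $b$. The sum \eqref{period} is now taken modulo a smaller open subgroup away from $p$, and weighted by its volume.

\begin{lem}\label{allperiods}
For $y$ near $z$, if $P(\phi_y,\chi)=0$ then $P_b(\phi_y,\chi)=0$ for all $b$.
\end{lem}

\begin{proof}
For $v\nmid p$ let $\Pi_v$ be the representation of $B_v^\times$ generated by $\phi_y$. Treating one place at a time, it suffices to show that a $(K_v^\times,\chi^{-1})$-equivariant functional on $\Pi_v$ that kills $\phi_y$ is zero.

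Suppose $v\nmid\grn q$. The functional gives a Hecke eigenfunction on the vertices of the tree of $\mathrm{PGL}_2(F_v)$. The $K_v^\times$-orbits of vertices are indexed by a conductor $n\geq0$. The neighbors of conductor $n+1$ of a vertex of conductor $n$ are conjugate under $\CO_{K_v}^\times$, on which $\chi$ is trivial. So the function vanishes, by induction on $n$.

Suppose $v\mid\grn q$. Then the $R_v^\times$-invariants of $\Pi_v$ form a line. If $v$ is $q$ or $v_0$, then $B_v^\times/F_v^\times$ is compact, so $\Pi_v$ is irreducible. Its $K_v^\times$-invariants are spanned by $\phi_y$, by toric multiplicity one, and $\chi$ is trivial on $K_v^\times$. The claim follows in this case.

In the remaining case $v$ splits. The Bernstein center acts on $\phi_y$ through the semisimplified Weil representation of $\CV_y$, since this holds at classical points. If $\pi_v$ is not special, then by (g2) only one irreducible representation has this supercuspidal support. If $\pi_v$ is special there is also a character $\mu\circ\det$. But this is not a subquotient of $\Pi_v$: its $\GL_2(\CO_v)$-projector kills every translate of $\phi_y$ for classical $y$, hence for all $y\in\CC$. So every irreducible subquotient of $\Pi_v$ is generic with the conductor of $\pi_v$, and has an $R_v^\times$-fixed vector. Thus $\Pi_v$ is irreducible with new vector $\phi_y$, which is a test vector.
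\end{proof}

By Proposition \ref{raise}(c) and Weierstrass preparation, for every $y$ near $z$ the function $P(\phi_y,\cdot)$ is non-zero and has a zero near $\chi_0$. Choosing $y\neq z$ suitably, we conclude:

\begin{coro}\label{point}
There is a point $(y,\chi)\in\CC\times\CX$ such that
\begin{itemize}
\item[(a)] $(\CV_y,\chi)$ is good, $\CV_y$ is ramified at $q$, and $\Sel^q(y,\chi)=0$;
\item[(b)] $P_b(\phi_y,\chi)=0$ for all $b$;
\item[(c)] $2j(y)\notin\Z$, and $P(\phi_y,\cdot)$ is not identically zero.
\end{itemize}
\end{coro}

\subsection{Overconvergent forms on $U(2,2)$}\label{U22}
We recall the facts we need. Let $G$ be the unitary group over $F$ of the skew-hermitian form $\left(\begin{smallmatrix}0&1_2\\-1_2&0\end{smallmatrix}\right)$ on $K^4$. Its Siegel parabolic is generated by elements $m(A)$ with $A\in\GL_2(K)$ and $n(\beta)$ with $\beta$ hermitian. Taking $A$ upper triangular gives a Borel subgroup.

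For a prime $w$ of $K$ unramified over $F$, let $[t_{w,1}]$ and $[t_{w,2}]$ be the usual $U$-operators of $m(\mathrm{diag}(\varpi_w,1))$ and $m(\varpi_w1_2)$, with $\varpi_w=p$ if $w\mid p$. For the chosen $w$ above $v\in S_0$, and for $w\mid q$, put $u_w=(\Nm w)^{-2}[t_{w,1}]$. Its non-zero eigenvalues are values $(\psi|\cdot|^{1/2})(\varpi_w)$, where $\psi$ is a character of the first factor $K_w^\times$ occurring in the normalized Jacquet module.

We use a tame level that equals $G(\CO_v)$ for $v\notin S_0\cup\{v_0,q\}$. At $v\in S_0\cup\{q\}$ it has an Iwahori factorization adapted to $u_w$, with unipotent part the integral points of the unipotent radical.

A holomorphic form has a weight $(k_{w,1}\geq k_{w,2})_{w\mid p}$, where we identify all primes $w\mid p$ of $K$ with the embeddings of $K$. Consider an eigenform of Iwahori level, with normalized Jacquet characters $\psi_{w,1},\psi_{w,2}$ on the diagonal torus of $m(\GL_2(K_w))$. Its \emph{parameters} are
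$$
\delta_{w,1}=\psi_{w,1}|\cdot|^{1/2}x^{k_{w,1}},\qquad
\delta_{w,2}=\psi_{w,2}|\cdot|^{1/2}x^{k_{w,2}-1}.
$$
Thus $\delta_{w,1}(p)$ and $(\delta_{w,1}\delta_{w,2})(p)$ are the eigenvalues of the normalized operators
$$
\sU_{w,1}=p^{k_{w,1}-2}[t_{w,1}],\qquad \sU_{w,2}=p^{k_{w,1}+k_{w,2}-4}[t_{w,2}].
$$
A $p$-adic weight is a choice of the restrictions of the parameters to $\Z_p^\times$.

Locally analytic overconvergent forms of $p$-adic weight are constructed for all $p$ in \cite[\S6]{BP}; we use the theory in degree zero, for the trivial Weyl element. For odd $p$ see also \cite{AIP,BR}. They have the following properties.

\begin{itemize}
\item[(O1)] Over an affinoid family of weights, they are the $H^0$ of a bounded complex of projective Banach modules that commutes with base change. A suitable product $\sU$ of the $\sU_{w,i}$ acts compactly on this complex. Classical forms of Iwahori level are overconvergent.
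\item[(O2)] A form has Fourier coefficients $a(T,g)$, for hermitian $T\geq0$ and $g\in G(\A_{F,f}^p)$, compatible with base change. For a classical form they are the highest weight coordinates of the usual coefficients. A form of finite slope is zero if all $a(T,g)$ vanish. It is cuspidal if they vanish whenever $\det T=0$.
\item[(O3)] The cuspidal eigensystems of finite slope, for the $\sU_{w,i}$, the $u_w$, and the spherical operators at split primes outside $S$, are the points of a reduced eigenvariety $\CE$. It is equidimensional, of the dimension of weight space. Classical cusp forms of very regular weight and small slope are Zariski dense in it.
\end{itemize}

Property (O2) is the usual $q$-expansion principle; we recall why it takes this form. The Shimura variety of $G$ is a union of components of a PEL variety with good reduction at $p$. Each component of its multiplicative ordinary locus, and of the boundary divisor there, contains a point above a zero-dimensional cusp. At such a cusp Mumford's construction trivializes the sheaves, and the coefficients are analytic functions on the Iwahori subgroup of the Levi. We take their values at $1$. The values at the dense set of rational points are obtained by changing $T$ and $g$.

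The space $\CE$ carries a four-dimensional pseudo-representation of $G_K$. Its specializations $\rho_x$ satisfy $\rho_x^c\cong\rho_x^\vee(1)$. We normalize them so that at a classical point $\Pi$ they correspond to $BC(\Pi)\otimes|\det|^{1/2}$, where $BC$ is base change to $\GL_4$ over $K$.

\begin{lem}\label{local}
For every $x\in\CE$:
\begin{itemize}
\item[(a)] $\rho_x$ is unramified away from $p$, $S_0$, $v_0$, and $q$;
\item[(b)] for the chosen $w$ above $v\in S_0\cup\{q\}$, $\rho_x|_{G_{K_w}}$ contains the unramified character $\varpi_w\mapsto u_w(x)$;
\item[(c)] for every $w\mid p$ there are non-zero maps $\CR(\delta_{w,1})\to D$ and $\CR(\delta_{w,1}\delta_{w,2})\to\wedge^2D$, where $D=D(\rho_x|_{G_{K_w}})$.
\end{itemize}
Moreover, on a dense Zariski open subset, $\rho_x$ contains no sum $\psi\oplus\eps\psi^{-c}$ of characters.
\end{lem}

\begin{proof}
By \S\ref{phiGamma} and (O3) it suffices to treat classical points $\Pi$ of very regular weight and small slope. The regularity forces the Arthur parameter of $\Pi$ \cite{Mok} to be generic. By \cite{CH,Car}, $\Pi$ is then tempered at all finite places. Also $\rho_x$ is pure of weight $-1$, has distinct Hodge--Tate weights, and satisfies local-global compatibility at all finite places.

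For $v$ as in (a), $G(\CO_v)$ is a special maximal compact subgroup. A tempered representation with a vector fixed by it is a constituent of a unitary unramified principal series. This gives (a).

For (b), recall that if a character $\psi$ of $\GL_1$ occurs in the Jacquet module of type $(1,3)$ of a tempered representation of $\GL_4$, then $\psi$ begins one of its segments. So $\psi$ is a subrepresentation of the Weil--Deligne representation. This proves (b) for split $v$. At $q$, the stable character of the packet of $\Pi_q$ is a sum with positive coefficients, and Jacquet functors are compatible with twisted endoscopic transfer \cite{Moe}, \cite[App.~C]{Xu}. So a character occurring for $\Pi_q$ also occurs for $BC(\Pi_q)$, and we conclude as before.

Part (c) comes from the triangulation attached to the refinement, which is non-critical since the slope is small. Finally, a character $\psi\subset\rho_x$ is algebraic of weight $-1$. So $\psi$ and $\eps\psi^{-c}$ have the same Hodge--Tate weights, and their sum cannot lie in $\rho_x$.
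\end{proof}

\subsection{A $p$-adic theta series}\label{theta}
Let $W=B$, regarded as a left $K$-space. Its hermitian form $\langle x,x'\rangle$ is the $K$-component of $x\bar x'$. The group $H=U(W)$ consists of the pairs $h=(t,b)\in(K^\times\times B^\times)/F^\times$ of equal norms, acting by $xh=t^{-1}xb$. Put $\phi(h)=\phi(b)$ and $\chi(h)=\chi(t)$. For $x=(x_1,x_2)\in W^2$ let $T(x)$ be the Gram matrix.

At $v\in S_0$ and $v\mid p$, write $X_i$ and $Y_i$ for the two rows of $x_i\in M_2(F_v)$. The $w$-component of $T(x)$ is $(X_i\wedge Y_j)$. Taking $t=(1,\det b)$ identifies $H(F_v)$ with $\GL_2(F_v)$. Then $h$ acts by $X_i\mapsto X_ib$ and $Y_i\mapsto Y_ib/\det b$, and $\chi(h)=\chi_w(\det b)^{-1}$.

Let $\omega$ be the Weil representation of $G$ on Schwartz functions on $W^2$, for the standard additive character $\mathbf e$ and trivial splitting characters:
$$
\omega(m(A))\Phi(x)=|\det A|_K\Phi(xA),\qquad
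\omega(n(\beta))\Phi(x)=\mathbf e(\tr\,\beta T(x))\Phi(x).
$$
At a finite place, let $\one(x)$ be $1$ if $\mathbf e(\tr\,\beta T(x))=1$ for all integral $\beta$, and $0$ otherwise. Summing over coset representatives gives
\begin{equation}\label{Uformula}
\begin{split}
[t_{w,1}]\Phi(x)&=\Nm w\cdot\one(x)\sum_{a\bmod w}\Phi(\varpi_wx_1,\,x_2+ax_1),\\
[t_{w,2}]\Phi(x)&=(\Nm w)^2\,\one(x)\,\Phi(\varpi_wx_1,\varpi_wx_2).
\end{split}
\end{equation}

For $v\nmid p$ let $\Phi_v$ be the characteristic function of the following set:
\begin{itemize}
\item $R_v\times R_v$, if $v\notin S_0\cup\{v_0\}$;
\item $\{x:\binom{X_1}{X_2}\in\grd^{-1}M_2(\CO_v),\ \binom{Y_1}{Y_2}\in R_v^\times\}$, if $v\in S_0$;
\item a small neighborhood of a $K_v$-basis of $W_v$, if $v=v_0$.
\end{itemize}
For $v\notin S_0\cup\{v_0,q\}$, the $\CO_K$-lattice $R_v\cong M_2(\CO_v)$ is even and self-dual. So $\Phi_v$ is fixed by the integral $m(A)$ and $n(\beta)$ and by the Fourier transform, hence by $G(\CO_v)$. For $v=q$ we have $\Phi_v=\one$. For $v\in S_0$, $\Phi_v$ is $\one$ times a function of the $Y_i$ alone. In both cases \eqref{Uformula} gives
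\begin{equation}\label{uw}
u_w\Phi_v=\Phi_v.
\end{equation}
Put $\Phi^p=\otimes_{v\nmid p}\Phi_v$, and choose the tame level to fix it.

At $p$, let $\Sigma$ be the set of $x\in M_2(\CO_{F_p})^2$ with $X_1,Y_1\in\Zp\times\Z_p^\times$ at every $v\mid p$. For $x\in\Sigma$ define $\xi_x\in\CA_j$ by
$$
\xi_x(u)=\prod_{v\mid p}(\delta_j\chi_w)(u\wedge X_1)\,(\delta_j\chi_{\bar w})(u\wedge Y_1),\qquad u\in\Omega.
$$
The arguments here are units. Put $\xi_x=0$ for $x\notin\Sigma$. Then $\chi(k)\,k\xi_{xk}=\xi_x$ for $k\in\Iw$. For $(y,\chi)\in\CC\times\CX$, let $\Theta(y,\chi)$ be the formal Fourier expansion with coefficients
\begin{equation}\label{coeff}
a(T,g)=\int_{H(F)\backslash H(\A_{F,f})}\ \sum_{\substack{x\in W^2\\T(x)=T}}(\omega(g)\Phi^p)(xh^p)\,\chi(h)\,\langle\phi_y(h),\xi_{xh_p}\rangle\,dh.
\end{equation}
The integrand is invariant under an open subgroup, and $W$ is definite. So this is a finite sum, and it is analytic in $(y,\chi)$.

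When \eqref{coeff} is unfolded, the data at $p$ enter only through the function of $u$ given by
$$
\Xi(x)=\sum_{h\in H(F_p)/\Iw}\chi(h)\,h\xi_{xh}.
$$

\begin{lem}\label{kernel}
The terms of this sum have disjoint supports. At $v\mid p$ put $s_i=u\wedge X_i$ and $s_i'=u\wedge Y_i$. Then $\Xi(x)(u)$ is the product over $v\mid p$ of
$$
\begin{cases}
\one(x)\,(\delta_v\chi_w)(s_1)\,(\delta_v\chi_{\bar w})(s_1')&\text{if $s_1s_1'\neq0$, $s_2\in s_1\Zp$, and $s_2'\in s_1'\Zp$,}\\
0&\text{otherwise.}
\end{cases}
$$
\end{lem}

\begin{proof}
Work at one $v$. A coset $b\,\Iw$ amounts to a lattice $\Lambda=\Z_p^2b^{-1}$ and a line in $\Lambda/p\Lambda$. Let $\Lambda^\vee$ be the dual lattice for $\wedge$. The term of this coset is non-zero at $u$ exactly when:
\begin{itemize}
\item the line is the one determined by $\Qp u$;
\item $X_1,X_2\in\Lambda$ and $Y_1,Y_2\in\Lambda^\vee$;
\item $X_1$ and $Y_1$ generate $\Lambda$ and $\Lambda^\vee$ modulo $\Qp u$.
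\end{itemize}
This forces $s_1s_1'\neq0$ and $\Lambda=\Zp\,u/s_1'+\Zp X_1$, so at most one coset contributes. For this $\Lambda$, we have $Y_1\in\Lambda^\vee$ if and only if $X_1\wedge Y_1\in\Zp$, and then $\Lambda^\vee=\Zp\,u/s_1+\Zp Y_1$. The conditions on $X_2$ and $Y_2$ now say that $s_2/s_1$, $X_2\wedge Y_1$, $s_2'/s_1'$, and $X_1\wedge Y_2$ lie in $\Zp$. They imply $X_2\wedge Y_2\in\Zp$. Finally, the characters of $\det b$ cancel in the value of the term.
\end{proof}

\begin{prop}\label{overconvergent}
For every $(y,\chi)\in\CC\times\CX$, $\Theta(y,\chi)$ is the expansion of an overconvergent eigenform, possibly zero. It satisfies $u_w=1$, and its parameters are
$$
\delta_{w,1}=\eps\delta_v\chi_w,\qquad\delta_{w,2}=1\qquad\text{for all $w\mid v\mid p$.}
$$
Its spherical eigenvalues are those of $(\CV_y\otimes\chi)\oplus1\oplus\eps$.
\end{prop}

\begin{proof}
Suppose first that $j=j(y)$ is classical, and that each $\chi_w$ equals $x^{m_w}$ on $\Z_p^\times$ for an integer $m_w$ with $|m_w|\leq j$. On $\Sigma$, the function $\xi_x$ is then the polynomial
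$$
\prod_{v\mid p}(u\wedge X_1)^{j+m_w}(u\wedge Y_1)^{j+m_{\bar w}}.
$$
It is pluriharmonic because $u\wedge u=0$, and it is a highest weight vector for the Levi. So \eqref{coeff} is the expansion of the classical theta lift of the algebraic automorphic form obtained by restricting $\phi_y\otimes\chi$ to polynomials. This lift is holomorphic of weight $(j+m_w+1,1)_w$ \cite{KV}. At split primes, the unramified theta correspondence adds $|\cdot|^{-1/2}\oplus|\cdot|^{1/2}$ to the parameter \cite{Mi}. This gives the spherical eigenvalues, and \eqref{uw} gives $u_w=1$.

The polynomial has degree $k_{w,1}-1$ in the $w$-component of $x$. So by \eqref{Uformula}, the operators $\sU_{w,1}$ and $\sU_{w,2}$ replace $\Xi(x)$ by
$$
\one(x)\sum_{a\bmod w}\Xi(\varpi_wx_1,x_2+ax_1)\qquad\text{and}\qquad\one(x)\,\Xi(\varpi_wx_1,\varpi_wx_2).
$$
By Lemma \ref{kernel} both equal $(\delta_v\chi_w)(p)\,\Xi(x)$. For the first, note that $s_2+as_1\in ps_1\Zp$ holds for exactly one $a$ if $s_2\in s_1\Zp$, and for none otherwise. The lift is fixed by the integral points of the Borel subgroup and has finite slope, so it has Iwahori level. The proposition thus holds at these points. They are Zariski dense in some connected affinoid open subset of $\CC\times\CX$.

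Since $\CC\times\CX$ is smooth and connected, it remains to prove the following. If the proposition holds at a Zariski dense set of points of a connected affinoid open $\CU$ on which $\phi_y$ is defined, then it holds at every point of $\CU$.

Let $\alpha\in\CO(\CU)^\times$ be the predicted eigenvalue of $\sU$. By (O1) the mapping fiber $C$ of $\sU-\alpha$ is a perfect complex. After any base change its $H^0$ is the module of forms with $\sU=\alpha$. On a dense Zariski open set, $H^0(C)$ commutes with specialization. So at a dense set of points, $\Theta$ lies in the span of the expansions of finitely many generators of $H^0(C)$. Taking minors, we see that $r\Theta$ is the expansion of an element of $H^0(C)$ for some non-zero $r\in\CO(\CU)$. By density and (O2), this element is an eigenform for all our operators.

Now restrict to a smooth curve through a given point, not contained in $\{r=0\}$, with local parameter $\tau$. Over its local ring, $\tau^n\Theta$ is the expansion of an eigenform for some $n\geq0$. If $n>0$, this form specializes to zero by (O2), so it is divisible by $\tau$. We may therefore take $n=0$ and specialize.
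\end{proof}

\begin{prop}\label{cusp}
At the point $(y,\chi)$ of Corollary \ref{point}, the form $\Theta(y,\chi)$ is cuspidal and non-zero.
\end{prop}

\begin{proof}
By Witt's theorem and definiteness, the $x$ with $T(x)=T$ form at most one $H(F)$-orbit.

Suppose $\det T=0$. If $x_1=0$ then $\Xi(x)=0$. Otherwise $x_2\in Kx_1$, and the stabilizer of $x$ is the torus $H_x=\{(t,x_1^{-1}tx_1)\}\cong K^\times/F^\times$. By Lemma \ref{kernel}, the translate of $\Xi(x)$ by $x_1\in B^\times$ is a constant multiple of
$$
\prod_{v\mid p}(\delta_v\chi_{\bar w})(u_{v,1})(\delta_v\chi_w)(u_{v,2}).
$$
Up to a constant, this is the sum of the disjointly supported functions $\chi(t)\,t\xi_\chi$ for $t\in K_p^\times/F_p^\times\CO_{K,p}^\times$. Unfold \eqref{coeff}, integrate first over $H_x$, and use the left $B^\times$-invariance of $\phi_y$. This expresses $a(T,g)$ as a finite linear combination of periods $P_b(\phi_y,\chi)$. These vanish, so $\Theta(y,\chi)$ is cuspidal by (O2).

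Now let $x$ be a $K$-basis of $W$. Then $\Xi(x)\in I(\delta)$, and unfolding gives
$$
a(T(x),m(A))=C_A\int_{H(\A_{F,f}^p)}\Phi^p(xAh)\,\chi(h)\,\langle\tilde\phi_y(h),\Xi(x)\rangle\,dh
$$
with $C_A\neq0$. Choose a basis $x^0$ of $W(\A_{F,f}^p)$ in the support of $\Phi^p$. We take it to be an $\CO_{K_v}$-basis of $R_v$ for $v\notin S_0\cup\{v_0\}$. The $h$ with $\Phi^p(x^0h)\neq0$ form an open set. By the definition of the $\Phi_v$, each of them is represented by a pair in $\widehat\CO_K^{p\times}\times\widehat R^{p\times}$.

Given $t\in\A_{K,f}^{p\times}$, choose $A$ with $xA=x^0(t,t)^{-1}$. Then $a(T(x),m(A))$ is a non-zero multiple of $\langle\tilde\phi_y(t),\Xi(x)\rangle$. So if $\Theta(y,\chi)=0$, every $\tilde\phi_y(t)$ kills $\Xi(x)$ for all bases $x$ of $W$. By continuity the same holds for all bases of $W\otimes\Qp$.

These functions span a dense subspace of $I(\delta)$. To see this, at each $v\mid p$ take $X_1=Y_1=(-a,1)$ with $a\in p\Zp$, and $X_2=Y_2=(p^{-n},0)$ with $n\geq0$. Scale $x$ to make $T(x)$ integral. The factor of $\Xi(x)$ at $u=(1,s)$ is then a non-zero multiple of $(1+as)^{2j}\mathbf 1_{p^n\Zp}(s)$. Since $2j\notin\Z$, its derivatives in $a$ at $a=0$ are non-zero multiples of all the functions $s^m\mathbf 1_{p^n\Zp}(s)$. The span is also stable under $\mathrm{PGL}_2(F_p)$, so it is dense.

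Thus $\Theta(y,\chi)=0$ would give $\tilde\phi_y(t)=0$ for all $t$. Then $P(\phi_y,\cdot)$ would vanish identically, contrary to Corollary \ref{point}(c).
\end{proof}

\subsection{From the cusp form to a Selmer class}\label{Ribet}

\begin{prop}\label{class}
If {\rm(Leo)} holds, then $\Sel^q(y,\chi)\neq0$ at the point of Corollary \ref{point}.
\end{prop}

\begin{proof}
Put $V_\chi=\CV_y|_{G_K}\otimes\chi$. By Propositions \ref{overconvergent} and \ref{cusp} there is a point $x\in\CE$ with $\rho_x=V_\chi\oplus1\oplus\eps$. Choose a smooth connected affinoid curve mapping to $\CE$, which passes through $x$ and meets the open set of Lemma \ref{local}. After a finite cover, the pseudo-representation on the curve is the trace of a sum of absolutely irreducible representations over its function field.

Let $\rho'$ be the summand whose reduction at $x$ contains $1$. It is not a character $\psi$. For then $\eps\psi^{-c}$, which reduces to $\eps$, would be another summand, contrary to the choice of the curve. The character $1$ occurs once in $\rho_x$, so $\rho'$ has a stable lattice whose reduction at $x$ has $1$ as its only irreducible quotient. This is Ribet's lemma: take the lattice generated by the image of an idempotent lifting that of $1$. Choose any stable lattices in the other summands, and let $\bar\rho$ be the fiber at $x$ of the sum. Then $\bar\rho$ has a quotient $E$ which is a non-split extension
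$$
0\to E_0\to E\to1\to0,\qquad E_0=\eps\ \text{ or }\ V_\chi.
$$
The general fiber of the family is semisimple. So by semicontinuity, $\bar\rho$ itself has properties (a), (b), and (c) of Lemma \ref{local}. By duality and semicontinuity, for $v\in S_0$ there is also a non-zero $G_{K_{\bar w}}$-map $\bar\rho\to\eps$.

Let $w$ be any prime of $K$ above $p$, and put $D=D(\bar\rho|_{G_{K_w}})$. It has a filtration whose graded pieces are, in some order,
$$
D^+=\CR(\eps\delta_v\chi_w),\qquad D^-=\CR(\delta_v^{-1}\chi_w),\qquad\CR,\qquad\CR(\eps).
$$
By (g3) and \eqref{hom0}, $D^+$ has no non-zero map to the other three. So the first map in (c) identifies $D^+$ with a saturated submodule $D_1\subset D$, and $D/D_1$ has graded pieces $D^-$, $\CR$, and $\CR(\eps)$.

The graded pieces of $\wedge^2(D/D_1)$ are $\CR(\eps)$, $D^-$, and $D^-(\eps)$. Again by (g3), $D^+$ has no non-zero map to these. Since $\delta_{w,2}=1$, the second map in (c) is a map $D^+\to\wedge^2D$. It therefore lands in $D_1\otimes(D/D_1)$, and so $H^0(D/D_1)\neq0$. As $H^0(D^-)=H^0(\CR(\eps))=0$, we conclude that
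\begin{equation}\label{split}
\text{the surjection $D/D_1\to\CR$ splits.}
\end{equation}

Suppose $E_0=\eps$. Then $D_1$ maps to zero in $D(E)$, so by \eqref{split} $E$ splits at every prime above $p$. Next let $w$ be the chosen prime above $v\in S_0\cup\{q\}$. By (b), $\bar\rho$ has a non-zero $G_{K_w}$-fixed vector. Neither $\eps$ nor $V_\chi$ has one, by (g2) and because $\CV_y$ is ramified at $q$. So this vector maps onto the quotient $1$, and $E$ splits at $w$. For $v\in S_0$, the $G_{K_{\bar w}}$-map $\bar\rho\to\eps$ kills $V_\chi$ by (g2), so $E$ splits at $\bar w$ too. By (a), $E$ is unramified at all remaining primes except possibly $v_0$.

By Kummer theory, the class of $E$ is thus an element
$$
\mathbf u\in\CO_K[1/v_0]^\times\otimes L=\CO_F[1/v_0]^\times\otimes L
$$
whose logarithm vanishes at every prime above $p$. Summing these logarithms gives $\ord_{v_0}(\mathbf u)\log_p\Nm v_0=0$. So $\mathbf u\in\CO_F^\times\otimes L$, and (Leo) gives $\mathbf u=0$. This is impossible, since $E$ is non-split.

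Hence $E_0=V_\chi$, and $E$ is a non-zero class in $H^1(G_{K,S\cup\{q\}},V_\chi)$. At $w\mid p$ the image of $D_1$ in $D(E)$ is the submodule $D^+$ of $D(V_\chi)$. So \eqref{split} says that the class dies in $H^1(D^-)$. The condition at $q$ is automatic, since $H^1(F_q,\bV)=0$ when $\CV_y$ is ramified at $q$. So the class lies in $\Sel^q(y,\chi)$.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thmB}}
The first assertion is Corollary \ref{odd}. Suppose $\dim H^1_f(K,V)=1$ and (Leo) holds. If $L'(f,K,1)=0$, then (tors) holds, and Corollary \ref{point}(a) contradicts Proposition \ref{class}. So $L'(f,K,1)\neq0$. Since the root number is $-1$, we get $\ord_{s=1}L(f,K,s)=1$. \qed

\begin{rmk}\label{hyps}
We record where the hypotheses are used.
\begin{itemize}
\item[(i)] Hypothesis (Leo) is used once, to exclude $E_0=\eps$ in Proposition \ref{class}. Without it, the proof shows that a counterexample to Theorem \ref{thmA} would be a counterexample to Leopoldt's conjecture for $F$ and $p$. We have not been able to remove it.
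\item[(ii)] That $p$ splits completely and is prime to $\grn$ provides simple roots $\alpha_v$ of non-critical slope. It also lets us work over $\Qp$ at every prime above $p$. The method needs finite slope, so it does not reach primes at which $\pi$ is supercuspidal.
\item[(iii)] Hypothesis (ncm) enters in (g1), Lemma \ref{adjoint}, Proposition \ref{GZprop}, and the choice of $\gamma$. The residual representation never appears.
\item[(iv)] Hypothesis (JL) supplies a Shimura curve with CM points by $K$, to which the theorem of Cornut and Vatsal applies.
\item[(v)] Lemma \ref{local} uses Mok's endoscopic classification. The results on which \cite{Mok} was originally conditional are the subject of \cite{AGIKMS} and \cite{HD}.
\end{itemize}
\end{rmk}

\section{Theorem A follows from Theorem B}

Let $f$, $p$, and $\lambda$ be as in Theorem \ref{thmA}, with $\dim H^1_f(F,V)=r\leq1$. Write the root number of $f$ as $(-1)^{r'}$ with $r'\in\{0,1\}$.

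The conditions on $K$ in Theorem \ref{thmB} prescribe $\eta$ at finitely many places. They force $f\otimes\eta$ to have root number $(-1)^{1-r'}$. By the theorem of Friedberg and Hoffstein \cite[Thm.~B]{FH}, there is such a $K$ with
$$
\ord_{s=1}L(f\otimes\eta,s)=1-r'.
$$
The form $f\otimes\eta$ also satisfies (JL) and (ncm). So (GZK) gives $\dim H^1_f(F,V\otimes\eta)=1-r'$, and therefore
$$
\dim H^1_f(K,V)=r+1-r'.
$$
This number is odd by Theorem \ref{thmB}. So $r=r'$, and the dimension is $1$. Theorem \ref{thmB} now gives $\ord_{s=1}L(f,K,s)=1$, whence $\ord_{s=1}L(f,s)=r$. The remaining assertions of Theorem \ref{thmA} follow from (GZK).

Theorem A$'$ is the case $M_f=\Q$, in which $\dim H^1_f(F,V)$ is the corank of the $p^\infty$-Selmer group. The hypotheses of Theorem A$''$ give $\dim H^1_f(F,V)=r$ for every $\lambda$. We may therefore apply Theorem \ref{thmA} with any prime $p$ that splits completely in $F$ and is prime to $\grn$.

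\begin{thebibliography}{AGIKMS}

\bibitem[AIP]{AIP} F.~Andreatta, A.~Iovita, V.~Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).

\bibitem[AIS]{AIS} F.~Andreatta, A.~Iovita, G.~Stevens, \emph{Overconvergent Eichler--Shimura isomorphisms}, J. Inst. Math. Jussieu 14 (2015).

\bibitem[AGIKMS]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[BJPV]{BJPV} M.~Bansal, S.~Jha, A.~Pal, G.~Venkat, \emph{A $p$-converse theorem for real quadratic fields}, arXiv:2504.21799.

\bibitem[BC]{BC} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Be]{Be} D.~Benois, \emph{$p$-adic heights and $p$-adic Hodge theory}, M\'em. Soc. Math. Fr. 167 (2021).

\bibitem[BD]{BD} M.~Bertolini, H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Zp$-extensions}, Ann. of Math. 162 (2005).

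\bibitem[BP]{BP} G.~Boxer, V.~Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[BR]{BR} R.~Brasca, G.~Rosso, \emph{Eigenvarieties for non-cuspidal modular forms over certain PEL Shimura varieties}, arXiv:1605.05065.

\bibitem[Br]{Br} A.~Brumer, \emph{On the units of algebraic number fields}, Mathematika 14 (1967).

\bibitem[BSTW]{BSTW} A.~Burungale, C.~Skinner, Y.~Tian, X.~Wan, \emph{Zeta elements for elliptic curves and applications}, arXiv:2409.01350.

\bibitem[BT]{BT} A.~Burungale, Y.~Tian, \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

\bibitem[Car]{Car} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[Ca]{Ca} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

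\bibitem[CGLS]{CGLS} F.~Castella, G.~Grossi, J.~Lee, C.~Skinner, \emph{On the anticyclotomic Iwasawa theory of rational elliptic curves at Eisenstein primes}, Invent. Math. 227 (2022).

\bibitem[CW]{CW} F.~Castella, X.~Wan, \emph{Perrin-Riou's main conjecture for elliptic curves at supersingular primes}, Math. Ann. 389 (2024).

\bibitem[Ch]{Ch} G.~Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. Reine Angew. Math. 570 (2004).

\bibitem[CH]{CH} G.~Chenevier, M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).

\bibitem[CE]{CE} R.~Coleman, B.~Edixhoven, \emph{On the semi-simplicity of the $U_p$-operator on modular forms}, Math. Ann. 310 (1998).

\bibitem[CV1]{CV1} C.~Cornut, V.~Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005).

\bibitem[CV2]{CV2} C.~Cornut, V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, London Math. Soc. Lecture Note Ser. 320 (2007).

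\bibitem[FLS]{FLS} N.~Freitas, B.~V.~Le Hung, S.~Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).

\bibitem[FH]{FH} S.~Friedberg, J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).

\bibitem[GP]{GP} B.~Gross, D.~Prasad, \emph{Test vectors for linear forms}, Math. Ann. 291 (1991).

\bibitem[GZ]{GZ} B.~Gross, D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem[HD]{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Ha]{Ha} D.~Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. Reine Angew. Math. 730 (2017).

\bibitem[JLZ]{JLZ} D.~Jetchev, D.~Loeffler, S.~L.~Zerbes, \emph{Heegner points in Coleman families}, Proc. Lond. Math. Soc. 122 (2021).

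\bibitem[KV]{KV} M.~Kashiwara, M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst, L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Ki]{Ki} C.-H.~Kim, \emph{On the soft $p$-converse to a theorem of Gross--Zagier and Kolyvagin}, Math. Ann. 387 (2023).

\bibitem[Ko]{Ko} V.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Mi]{Mi} A.~M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[Moe]{Moe} C.~M{\oe}glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007).

\bibitem[Mok]{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

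\bibitem[Ne1]{Ne1} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[Ne2]{Ne2} J.~Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, London Math. Soc. Lecture Note Ser. 320 (2007).

\bibitem[New]{New} J.~Newton, \emph{Geometric level raising for $p$-adic automorphic forms}, Compos. Math. 147 (2011).

\bibitem[NT]{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[OA]{OA} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint (2026), github.com/openai/math.

\bibitem[Po]{Po} J.~Pottharst, \emph{Analytic families of finite-slope Selmer groups}, Algebra Number Theory 7 (2013).

\bibitem[PX]{PX} J.~Pottharst, L.~Xiao, \emph{On the parity conjecture in finite-slope families}, arXiv:1410.5050.

\bibitem[Sk]{Sk} C.~Skinner, \emph{A converse to a theorem of Gross, Zagier, and Kolyvagin}, Ann. of Math. 191 (2020), 329--354.

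\bibitem[SU]{SU} C.~Skinner, E.~Urban, \emph{Vanishing of $L$-functions and ranks of Selmer groups}, Proc. ICM Madrid, vol.~II (2006).

\bibitem[Sw]{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[Wa]{Wa} X.~Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma 3 (2015).

\bibitem[Xu]{Xu} B.~Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. 154 (2017).

\bibitem[YZZ]{YZZ} X.~Yuan, S.~Zhang, W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184 (2013).

\bibitem[ZhS]{ZhS} S.~Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. 153 (2001).

\bibitem[ZhW]{ZhW} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. 2 (2014).

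\end{thebibliography}
\end{document}
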